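\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title{Infinitely many self-shrinkers of higher genus bounded by a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many smooth, properly embedded self-shrinkers in $\R^3$ whose boundary is a straight line. They are non-orientable, of finite topological type, and of genus at least two. This answers a question of Bernstein and Ketover. Their Gaussian areas increase to $3/2$, so the densities of boundary singularities of mean curvature flow have a finite accumulation point.
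\end{abstract}
\maketitle

\section*{Introduction}
\pagestyle{plain}

This paper is about self-shrinkers in $\R^3$ whose boundary is the vertical axis $L$. A surface $M$ is a \emph{shrinker} if its mean curvature vector is $-x^\perp/2$. Equivalently, $M$ is critical for the Gaussian area
$$F(M)=\int_M\rho,\qquad \rho(x)=\frac1{4\pi}e^{-|x|^2/4}.$$
If $\partial M=L$, the surfaces $\sqrt{-t}\,M$, $t<0$, move by mean curvature with fixed boundary. Such flows model the singularities that form on the boundary of a moving surface \cite{W3}. The trivial examples are the half-planes, which have $F=1/2$.

White \cite{W4} proved that half-planes are the only orientable embedded examples, in analogy with a theorem of Hardt and Simon \cite{HS}. He also showed that a non-orientable example exists, by forcing a flow to become singular at its boundary. His argument yields one example, and that example may be a M\"obius band. Bernstein and Ketover \cite[Question 7.9]{BK} asked whether a line bounds embedded non-orientable shrinkers of higher genus. Here the genus of a non-orientable surface is its number of cross-caps.

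We show that there are infinitely many.

\begin{theorem}\label{main}
There are smooth, connected, properly embedded shrinkers $M_1,M_2,\dots$ in $\R^3$ with $\partial M_k=L$ such that:
\begin{enumerate}
\item $F(M_k)$ is strictly increasing in $k$ and tends to $3/2$;
\item $M_k$ is invariant under reflection in the plane $\{x_3=0\}$;
\item $M_k$ is non-orientable, has finite topological type, and has genus at least two.
\end{enumerate}
\end{theorem}

Here is an outline of the proof. Let $Y$ be the union of three half-planes meeting at equal angles along $L$. Then $F(Y)=3/2$, and this is the least Gaussian area of a surface that spans $L$ modulo two and is invariant under the rotation of order three about $L$. Hence $\Z_3$ acts freely on the spanning surfaces with $F<3/2$. On the other hand, one can lower the area of $Y$ near any point of $L$ by pulling two of the three sheets off the line. The rotation permutes the three ways of doing so. Using $N$ points of $L$, we get a $\Z_3$-equivariant family of dimension $N-1$ that lies below the level $3/2$. The corresponding min-max values $c_N$ are less than $3/2$, and a Borsuk--Ulam theorem forces them to tend to $3/2$. We realize each $c_N$ by a varifold, using the Allen--Cahn equation. The bound $F<3/2$ makes its density less than $3/2$ on $L$ and less than $2$ elsewhere. Together with a parity count, this leaves only planes and half-planes as tangent cones, so the varifold is smooth.

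The corresponding problem for minimal surfaces in $S^3$ bounded by a great circle was solved in \cite{BK} with large groups of symmetries. These are not available here. A linear isometry that preserves an embedded surface with boundary $L$ fixes the conormal at the origin, so there are at most four such isometries. In our argument $\Z_3$ acts on the space of surfaces and preserves none of the solutions.

The mechanism, in which critical values accumulate from below at the level of a fixed point, is that of Clark's theorem for even functionals \cite{Cl}. Spanning a curve by Allen--Cahn sections of a line bundle was proposed by Fr\"ohlich and Struwe \cite{FS} and developed, for compact boundaries in Euclidean space, by Guaraco and Lynch \cite{GL}. For Allen--Cahn min-max on closed manifolds see \cite{Gu,GG}. The density bounds are Gaussian versions of those of Ekholm, White and Wienholtz \cite{EWW}. The use of such bounds together with parity to classify cones appears in Tinaglia \cite{Ti} for minimal surfaces and in White \cite{W4} for flows.

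Section~\ref{proof} contains the regularity theory and the construction. The two estimates on $c_N$ are proved in Section~\ref{widths}. In Section~\ref{apps} we deduce the topological assertions and a consequence for singularities of the flow.

\section{Proof of Theorem \ref{main}}\label{proof}

We first fix a weak notion of shrinker and prove a density estimate for it. Let $(r,\theta,z)$ be cylindrical coordinates about $L$. A \emph{section} is a real function $u(r,\theta,z)$ on $(0,\infty)\times\R\times\R$ such that
$$u(r,\theta+2\pi,z)=-u(r,\theta,z).$$
On a ball in $\R^3\setminus L$, a section is an ordinary function defined up to sign. Thus $u^2$, $|\nabla u|$, and the product of two sections are functions on $\R^3\setminus L$. A vector field is \emph{tangent to $L$} if it is vertical at the points of $L$.

\begin{definition}\label{weak}
An integer rectifiable $2$-varifold $V$ in $\R^3$ with $F(V):=\int\rho\,d\|V\|<\infty$ is a \emph{weak shrinker bounded by $L$} if:
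\begin{enumerate}
\item[(a)] $\int(\dv_VX-\frac12x^\perp\cdot X)\,d\|V\|=0$ for every smooth, compactly supported vector field $X$ tangent to $L$;
\item[(b)] there is a section with values $\pm1$, locally of bounded variation in $\R^3\setminus L$, whose jump set agrees up to a set of zero area with the set where $V$ has odd multiplicity.
\end{enumerate}
It is a \emph{weak shrinker without boundary} if \textup{(a)} holds for all smooth, compactly supported $X$, and \textup{(b)} holds with a function on $\R^3$ in place of a section.
\end{definition}

The density $\Theta(V,p)=\lim_{s\to0}\|V\|(B_s(p))/(\pi s^2)$ and tangent cones exist at every point, by the monotonicity formula. This is so at $p\in L$ as well, because the radial fields centered at $p$ are then tangent to $L$.

A tangent cone $C$ at $p$ is again a weak shrinker, with $F(C)=\Theta(V,p)$. It is bounded by $L$ if $p$ is a boundary point, and has no boundary otherwise. Indeed, away from the boundary $C$ is integral by Allard's compactness theorem \cite{A1}. It gives no mass to $L$, because the mass ratios at points of $L$ are locally uniformly bounded. Condition (a) holds because $x^\perp=0$ on a cone. Condition (b) follows from compactness in $BV$ and the following theorem of White \cite{W2}, applied in balls that miss the boundary: if integral varifolds converge with locally bounded first variation and their associated mod $2$ chains are cycles, then these chains converge to the chain associated with the limit.

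For $y\in\R^3$ and $\tau>0$ put
$$F_{y,\tau}(V)=\int\frac1{4\pi\tau}e^{-|x-y|^2/4\tau}\,d\|V\|(x).$$

\begin{proposition}\label{density}
Let $V$ be a weak shrinker, let $y\in\R^3$, and let $0<\tau\le1$.
\begin{enumerate}
\item[(i)] If $V$ has no boundary, or if $y\in L$, then $F_{y,\tau}(V)\le F(V)$.
\item[(ii)] Suppose that, near each point of $L\setminus\{0\}$, $V$ is a smooth surface with boundary $L$ and multiplicity one. Then $F_{y,\tau}(V)\le F(V)+\frac12$.
\end{enumerate}
The same bounds hold for $\Theta(V,y)$. Condition \textup{(b)} is not needed for these conclusions.
\end{proposition}

\begin{proof}
We adapt a computation of Colding and Minicozzi \cite{CM}. Fix $p\in\R^3$. For $0\le s<1$ put
$$\tau=1-s^2,\qquad G_s=\frac1{4\pi\tau}e^{-|x-sp|^2/4\tau},\qquad \xi_s=\frac{sx-p}{\tau}.$$
With $v=x-sp$ we have $\partial_s\log G_s=2s/\tau-v\cdot\xi_s/(2\tau)$ and $v/\tau-x=s\xi_s$. Therefore
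\begin{equation}\label{identity}
\dv_V(G_s\xi_s)-\tfrac12x^\perp\cdot G_s\xi_s=\partial_sG_s+\tfrac s2G_s|\xi_s^\perp|^2.
\end{equation}
Also $G_s=\tau^{-1}e^{|p|^2/4}e^{-|sx-p|^2/4\tau}\rho$. Hence $f(s)=\int G_s\,d\|V\|$ is continuous on $[0,1)$ and differentiable on $(0,1)$, with $f(0)=F(V)$. For $0<s<1$ the field $G_s\xi_s$ decays fast enough to be cut off at infinity.

If $V$ has no boundary, or if $p\in L$, we may use $G_s\xi_s$ in (a). Then \eqref{identity} gives $f'\le0$.

In case (ii), let $\nu$ be the outward unit conormal along $L\setminus\{0\}$. By the divergence theorem, the integral in (a) equals $\int_LX\cdot\nu$ for arbitrary $X$. The origin can be cut out because $\|V\|(B_\delta(0))=O(\delta^2)$. Let $d=\dist(p,L)$. On $L$ we have $\xi_s\cdot\nu=-p\cdot\nu/\tau\le d/\tau$. So
$$f'(s)\le\frac d\tau\int_LG_s=\frac{d}{\sqrt{4\pi}\,\tau^{3/2}}\,e^{-s^2d^2/4\tau}.$$
The substitution $t=sd/\sqrt\tau$ shows that the integral of the right side over $(0,1)$ is at most $1/2$.

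Given $y$ and $\tau<1$, take $s=\sqrt{1-\tau}$ and $p=y/s$. This proves (i) and (ii) for $\tau<1$. The case $\tau=1$ and the density bounds follow from Fatou's lemma as $\tau\to1$ and $\tau\to0$.
\end{proof}

\begin{proposition}\label{regularity}
Let $V$ be a weak shrinker. Suppose either that $V$ has no boundary and $F(V)<2$, or that $V$ is bounded by $L$ and $F(V)<3/2$. Then $V$ is a smooth, connected, properly embedded shrinker with multiplicity one. In the first case it may be empty, and in the second case its boundary is $L$.
\end{proposition}

\begin{proof}
\noindent\textsl{Interior points of density less than two.} Let $p$ be such a point of any weak shrinker, and let $C$ be a tangent cone at $p$. By Proposition~\ref{density}(i), $\Theta(C,q)<2$ for all $q$. A tangent cone to $C$ at $q\ne0$ is invariant under translation along $q$. It is therefore a sum of $m$ half-planes, counted with multiplicity, and $m<4$. By (b), $m$ is even. So $m$ is $0$ or $2$, and when $m=2$ stationarity makes the two half-planes opposite.

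By Allard's regularity theorem \cite{A1}, $C$ is smooth with multiplicity one away from the origin. Its link consists of disjoint great circles, so there is at most one. By Allard's theorem again, $p$ is a regular point or lies outside the support. Together with Proposition~\ref{density}(i), this proves smoothness when $V$ has no boundary.

\smallskip
\noindent\textsl{Boundary points.} Now let $V$ be bounded by $L$, and let $C$ be a tangent cone at $p\in L$. Applying Proposition~\ref{density}(i) twice, we get
$$\Theta(C,q)\le F(C)=\Theta(V,p)\le F(V)<\tfrac32\qquad\text{for }q\in L.$$
A tangent cone to $C$ at $q\in L\setminus\{0\}$ is a sum of $m<3$ half-planes bounded by $L$. A section changes sign on going once around $L$, so (b) forces $m$ to be odd. Thus $m=1$ and $\Theta(C,q)=1/2$. By Allard's boundary regularity theorem \cite{A2} and Schauder estimates, near a boundary point of density $1/2$ the varifold is a smooth surface with boundary $L$ and multiplicity one.

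Proposition~\ref{density}(ii) now applies to $C$ and shows that all its densities are less than $2$. Hence $C$ is smooth with multiplicity one away from the origin. Its link consists of a half great circle joining the two poles, and possibly some great circles. The link has length $2\pi F(C)<3\pi$, so there are no great circles.

Thus $\Theta(V,p)=1/2$, and $V$ is smooth near every point of $L$. Proposition~\ref{density}(ii) applies to $V$, and the first part of the proof gives smoothness everywhere.

\smallskip
\noindent\textsl{Connectedness.} Each component satisfies (a). By Proposition~\ref{density}(i), a component without boundary has $F\ge1$, and a component with boundary $L$ has $F\ge1/2$. The bound on $F(V)$ leaves room for only one component.
\end{proof}

We next set up the variational problem. Fix a smooth even function $W$ such that $W(t)=(1-t^2)^2/4$ for $|t|\le2$, $W'(t)>0$ for $t>1$, and $W''$ is a positive constant for large $t$. Put $\sigma=\int_{-1}^1\sqrt{2W}$. For a section $u$ and $\eps>0$, let
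$$e_1=\frac\eps2|\nabla u|^2\rho^{1/2},\qquad e_2=\frac{W(u)}{\eps}\rho^{3/2},\qquad E_\eps(u)=\frac1\sigma\int_{\R^3}(e_1+e_2)\,dx.$$
This is the Allen--Cahn energy of the metric $\rho\,|dx|^2$, whose area functional is $F$.

Let $\Hs$ be the space of sections, locally of class $H^1$ in $\R^3\setminus L$, with
$$\|u\|^2:=\int|\nabla u|^2\rho^{1/2}<\infty.$$
Wirtinger's inequality for antiperiodic functions gives
$$\int u^2r^{-2}\rho^{1/2}\le4\|u\|^2.$$
So $\Hs$ is a Hilbert space. Since $r^2\rho$ tends to zero both at $L$ and at infinity, this inequality and Rellich's theorem show that $\Hs$ embeds compactly in $L^2(\rho^{3/2}dx)$. It follows that $E_\eps$ is of class $C^{1,1}$ on $\Hs$, and that its gradient is a positive multiple of the identity plus a compact map. Its sublevel sets are bounded. Hence it satisfies the Palais--Smale condition.

\begin{proposition}\label{limit}
Let $u_j\in\Hs$ be critical points of $E_{\eps_j}$, where $\eps_j\to0$ and $E_{\eps_j}(u_j)\to c<\infty$. Then there is a weak shrinker $V$ bounded by $L$ with $F(V)=c$. If the $u_j$ are even in $z$, then $V$ can be chosen invariant under $z\mapsto-z$.
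\end{proposition}

\begin{proof}
A critical point $u$ of $E_\eps$ satisfies
\begin{equation}\label{EL}
\eps\int\rho^{1/2}\nabla u\cdot\nabla\psi+\frac1\eps\int\rho^{3/2}W'(u)\psi=0\qquad\text{for all }\psi\in\Hs.
\end{equation}
Taking $\psi=u-\max(-1,\min(u,1))$ gives $|u|\le1$. Away from $L$, $u$ is smooth.

\smallskip
\noindent\textsl{Step I: inner variations.} Let $X$ be smooth, compactly supported and tangent to $L$. Put $n=\nabla u/|\nabla u|$ where $\nabla u\neq0$. We claim that
\begin{equation}\label{inner}
\int e_1\bigl(\dv X-2n\cdot D_nX-\tfrac14x\cdot X\bigr)+e_2\bigl(\dv X-\tfrac34x\cdot X\bigr)=0.
\end{equation}
The flow $\Phi_t$ of $X$ preserves $L$, so it acts on sections. The section $u_t=u\circ\Phi_t$ solves an equation of the form \eqref{EL}, whose coefficients differ from the original ones by $O(t)$ and only on a compact set. Test both equations with $u_t-u$ and subtract. With $\eps$ fixed, this gives
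$$\|u_t-u\|^2\le C|t|\,\|u_t-u\|+C\|u_t-u\|_{L^2}^2.$$
Since $\|u_t-u\|_{L^2}\le C|t|$, we get $\|u_t-u\|\le C|t|$. As $u$ is critical and $E_\eps$ is $C^{1,1}$, it follows that $E_\eps(u_t)-E_\eps(u)=O(t^2)$. Changing variables in $E_\eps(u_t)$ and differentiating at $t=0$ gives \eqref{inner}.

\smallskip
\noindent\textsl{Step II: no energy escapes to infinity.} From now on $e_1,e_2$ refer to $u_j$, and constants do not depend on $j$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The field $X=\chi(|x|/R)\,x$ has derivative bounded independently of $R$. Using it in \eqref{inner} and letting $R\to\infty$, we find
$$\int|x|^2(e_1+e_2)\le C\int(e_1+e_2).$$
After passing to a subsequence, the measures $\sigma^{-1}e_i\,dx$ therefore converge to measures $\mu_i$ on $\R^3$, and $\mu=\mu_1+\mu_2$ has total mass $c$.

\smallskip
\noindent\textsl{Step III: no energy concentrates on $L$.} Take
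$$X=\chi(r/s)\,\eta(z)\,(x_1,x_2,0),$$
where $\eta\ge0$ is smooth with compact support and $s$ is small. Then $|DX|\le C$. On $\{r<s\}$ we have $\dv X=2\eta$, $n\cdot D_nX\le\eta+Cs$, and $|x\cdot X|\le Cs^2$. So \eqref{inner} gives
$$2\int_{\{r<s\}}\eta e_2\le C\int_{\{s\le r\le2s\}}(e_1+e_2)+Cs.$$
Letting $j\to\infty$ and then $s\to0$, we obtain $\mu_2(L)=0$.

Next let $\varphi\in C_c^\infty(\R^3)$ and take $\psi=W'(u_j)\varphi^2$ in \eqref{EL}. This gives
$$\int e_1W''(u_j)\varphi^2\le C\sqrt{\eps_j}.$$
On $[-1,1]$ we have $W''\ge-1$, and $W''(t)\ge1$ when $|t|\ge0.9$. Hence
$$\int e_1\varphi^2\le2\int_{\{|u_j|<0.9\}}e_1\varphi^2+C\sqrt{\eps_j}.$$
On the part of the support of $\varphi$ where $r\ge\eps_j$, interior estimates give $|\nabla u_j|\le C/\eps_j$. There $e_1\le Ce_2$ whenever $|u_j|<0.9$. For the remaining part, take $\psi=u_j\varphi^2\chi(r/\eps_j)^2$ in \eqref{EL}. Its support has volume $O(\eps_j^2)$, so Cauchy's inequality gives
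$$\int_{\{r<\eps_j\}}e_1\varphi^2\le C\eps_j.$$
In the limit, $\int\varphi^2d\mu_1\le C\int\varphi^2d\mu_2$, where $C$ depends only on a ball containing the support of $\varphi$. Thus $\mu_1(L)=0$, and so $\mu(L)=0$.

\smallskip
\noindent\textsl{Step IV: the limit varifold.} We use the theorem of Hutchinson and Tonegawa \cite[Theorem 1]{HT}; see \cite[Appendix B]{Gu} for its adaptation to a Riemannian metric. It is a local statement about uniformly bounded solutions with bounded energy. It says that, along a subsequence:
\begin{itemize}
\item $u_j\to u$ in $L^1_{\rm loc}$, where $u$ has values $\pm1$ and locally bounded variation;
\item $e_1-e_2\to0$ in $L^1_{\rm loc}$;
\item the varifolds with weights $\sigma^{-1}(e_1+e_2)\,dx$ and tangent planes $(\nabla u_j)^\perp$ converge to a varifold that is integral for the given metric;
\item the multiplicity of the limit is odd almost everywhere on the jump set of $u$, and even almost everywhere off it.
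\end{itemize}
Apply this in countably many balls covering $\R^3\setminus L$. We obtain a limit section $u$ and a limit varifold $\rho V$, where $V$ is integer rectifiable for the Euclidean metric and satisfies (b). By Steps II and III, $\mu=\rho\|V\|$ on all of $\R^3$, and $F(V)=c$.

Since $\mu(L)=0$, we can pass to the limit in \eqref{inner}. The result is
$$\int\rho\,\bigl(\dv_VX-\tfrac12x\cdot X\bigr)\,d\|V\|=0,$$
which is (a) for the field $\rho X$. The symmetry of the $u_j$ passes to $V$.
\end{proof}

Let $\Hs_e\subset\Hs$ be the closed subspace of sections that are even in $z$. Define
$$(Tu)(r,\theta,z)=u(r,\theta+\tfrac{4\pi}3,z).$$
Then $T^3$ is the identity, and $T$ is an isometry of $\Hs_e$ that preserves $E_\eps$. It rotates the zero set of a section by $2\pi/3$ about $L$. Put $\zeta=e^{2\pi i/3}$ and
$$J_N=\Bigl\{a\in\C^N:\ a_k^3\in[0,\infty)\text{ for all }k,\ \sum_k|a_k|=1\Bigr\}.$$
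This is the join of $N$ copies of $\Z_3$. It is $(N-2)$-connected, and multiplication by $\zeta$ acts freely on it. Define
$$c_N(\eps)=\inf_h\ \max_{a\in J_N}E_\eps(h(a)),\qquad c_N=\liminf_{\eps\to0}c_N(\eps),$$
where $h$ ranges over the continuous maps $J_N\to\Hs_e$ with $h(\zeta a)=Th(a)$. The next proposition is proved in Section~\ref{widths}.

\begin{proposition}\label{values}
We have $c_N<3/2$ for every $N$, and $c_N\to3/2$ as $N\to\infty$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{main}.} The negative gradient flow of $E_\eps$ preserves $\Hs_e$ and commutes with $T$. It therefore preserves the class of maps $h$. By the Palais--Smale condition and the min-max principle, $E_\eps|_{\Hs_e}$ has a critical point with energy $c_N(\eps)$. The gradient of $E_\eps$ at an even section is even, so this point is critical in $\Hs$.

Fix $N$ and choose $\eps_j\to0$ with $c_N(\eps_j)\to c_N$. Proposition~\ref{limit} gives a weak shrinker bounded by $L$, invariant under $z\mapsto-z$, with $F=c_N<3/2$. By Proposition~\ref{regularity} it is a smooth, connected, properly embedded shrinker with boundary $L$. By Proposition~\ref{values}, a subsequence of the $c_N$ is greater than $1/2$ and increases strictly to $3/2$. This proves (1) and (2). Assertion (3) follows from Theorem~\ref{topology} below. \qed

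\medskip
\noindent{\bf Remarks}
\begin{enumerate}
\item The constant $3/2$ in Proposition~\ref{regularity} is sharp, since $Y$ is a weak shrinker bounded by $L$.
\item The surfaces $M_k$ are told apart by their Gaussian areas. We do not compute their genera, and we do not prove that the genera are unbounded.
\end{enumerate}

\section{The numbers $c_N$}\label{widths}

We now prove the two assertions of Proposition~\ref{values}.

\medskip
\noindent\textsl{The upper bound.} Write $\R^3=\C\times\R$. The section $u_Y=\operatorname{sign}\cos(3\theta/2)$ is fixed by $T$. Its jump set is $Y$, the union of the half-planes $\theta=\pm\pi/3$ and $\theta=\pi$.

Let $\ell>0$. For $a\in J_N$ and $1\le k\le N$, let $\Delta_k(a)$ be the tetrahedron with vertices
$$(0,\,3k\ell\pm\ell),\qquad(\ell a_ke^{\pm i\pi/3},\,3k\ell).$$
It lies in one of the three wedges bounded by $Y$, and it collapses to a segment of $L$ when $a_k=0$. These $N$ tetrahedra and their mirror images in $\{z=0\}$ are pairwise disjoint. Fix $\ell$ so small that, for every $a$, they all lie in the part of the unit ball where $\rho\ge0.99\rho(0)$.

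Let $u_a$ be obtained from $u_Y$ by changing its sign inside the $2N$ tetrahedra. Let $\Sigma_a$ be the closure of its jump set. Then $u_{\zeta a}=Tu_a$. Also $\Sigma_a$ contains $L$, because one of the three half-planes is left intact next to each tetrahedron.

To pass from $Y$ to $\Sigma_a$, we delete the two faces of each tetrahedron that lie in $Y$ and insert the other two. For $\Delta_k(a)$, the deleted faces have total area $2\ell^2|a_k|$. The inserted faces have total area
$$\sqrt3\,\ell^2|a_k|\sqrt{1+|a_k|^2/4}\le\tfrac{\sqrt{15}}2\,\ell^2|a_k|\le1.94\,\ell^2|a_k|.$$
Since $\sum|a_k|=1$, it follows that
\begin{equation}\label{gain}
F(\Sigma_a)\le\tfrac32-\delta\quad\text{for all }a\in J_N,\qquad\text{where }\delta=0.08\,\rho(0)\ell^2.
\end{equation}

We turn these surfaces into elements of $\Hs_e$. Given $\eta>0$, choose an odd $C^1$ function $q:\R\to[-1,1]$, equal to $1$ on some $[t_0,\infty)$, such that $e=\frac12q'^2+W(q)$ satisfies $\int_\R e\le(1+\eta)\sigma$. Put
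$$d_a=u_a\dist(\cdot,\Sigma_a),\qquad h(a)=q\bigl(\rho^{1/2}d_a/\eps\bigr).$$
The section $d_a$ is locally Lipschitz, with $|d_a|\le|x|$ and $|\nabla d_a|=1$ almost everywhere. It depends continuously on $a$ in the topology of locally uniform convergence. Since $|\nabla d_a|=1$, the weak continuity of $\nabla d_a$ in $L^2_{\rm loc}$ is strong continuity. Moreover $|\nabla h(a)|\le C\eps^{-1}\rho^{1/2}(1+|x|^2)$. Hence $h:J_N\to\Hs_e$ is continuous, and $h(\zeta a)=Th(a)$.

For the section $h(a)$ we have
\begin{equation}\label{integrand}
e_1+e_2\le\frac{\rho^{3/2}}\eps\Bigl(1+\frac{|d_a||x|}4\Bigr)^2e\bigl(\rho^{1/2}d_a/\eps\bigr).
\end{equation}
The right side vanishes unless $|d_a|\le t_0\eps\rho^{-1/2}$.

Let $R\ge10$. Outside $B_R(0)$ we have $|d_a|=\dist(\cdot,Y)$. On the sphere of radius $s$, the points within distance $b$ of $Y$ have area at most $12\pi sb$. So the integral of \eqref{integrand} outside $B_R(0)$ is at most
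$$C\int_R^\infty s(1+s^2)^2e^{-s^2/4}\,ds,$$
with $C$ independent of $a$, $\eps$ and $R$.

Inside $B_R(0)$, only points with $|d_a|=O(\eps)$ contribute. Those whose nearest point in $\Sigma_a$ lies on an edge fill a volume $O(\eps^2)$, and they contribute $O(\eps)$. The others lie on segments of length $O(\eps)$ normal to the faces. Along the normal segment through a point $y$ of a face, the integral of \eqref{integrand} over these points is at most $\rho(y)\int_\R e+o(1)$. All these estimates are uniform in $a$. Letting $\eps\to0$ and then $R\to\infty$, we get
$$\limsup_{\eps\to0}\ \max_{a\in J_N}E_\eps(h(a))\le(1+\eta)\sup_{a\in J_N}F(\Sigma_a).$$
As $\eta$ is arbitrary, \eqref{gain} gives $c_N\le3/2-\delta$.

\medskip
\noindent\textsl{The lower bound.} For a section $v$ with values $\pm1$, let
$$\Per(v)=\tfrac12\int_{\R^3\setminus L}\rho\,|Dv|.$$
Choose smooth sections $\varphi_1,\varphi_2,\dots$ with compact support in $\R^3\setminus L$ such that the only locally integrable section orthogonal to all of them is zero. Define
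$$P_i(u)=\sum_{k=0}^2\zeta^{-k}\int(T^ku)\,\varphi_i\,dx\in\C.$$
Then $P_i(Tu)=\zeta P_i(u)$.

Dold's theorem \cite{Do} says that there is no equivariant map from an $n$-connected $\Z_3$-space to a free $\Z_3$-complex of dimension at most $n$. Let $N\ge3$ and $m=\lfloor(N-1)/2\rfloor$. The unit sphere of $\C^m$ has dimension at most $N-2$. So every continuous equivariant map $J_N\to\C^m$ has a zero. In particular, the image of every admissible $h$ contains a section at which $P_1,\dots,P_m$ vanish.

It follows that there are $\eps_j\to0$ and $w_j\in\Hs_e$ with
$$\limsup_jE_{\eps_j}(w_j)\le c_N,\qquad P_1(w_j)=\dots=P_m(w_j)=0.$$
We apply the compactness and lower semicontinuity parts of the Modica--Mortola theorem \cite{Mo} locally in $\R^3\setminus L$. A subsequence of the $w_j$ converges in $L^1_{\rm loc}$ to a section $v_N$ with values $\pm1$, such that
$$\Per(v_N)\le c_N,\qquad P_1(v_N)=\dots=P_m(v_N)=0.$$
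By compactness in $BV$, a subsequence of the $v_N$ converges to a section $v$ with values $\pm1$, such that $\Per(v)\le\liminf_Nc_N$ and $P_i(v)=0$ for all $i$.

Real numbers $b_0,b_1,b_2$ with $\sum\zeta^{-k}b_k=0$ are equal. Hence $Tv=v$, and so
$$v(r,\theta+\tfrac{2\pi}3,z)=v(r,\theta+2\pi,z)=-v(r,\theta,z).$$
Thus $v$ jumps at least three times on almost every horizontal circle centered on $L$. Keeping only the angular derivative in $\Per(v)$, we obtain
$$\liminf_{N\to\infty}c_N\ge\Per(v)\ge3\int_{\R}\int_0^\infty\rho\,dr\,dz=\tfrac32.$$
This completes the proof of Proposition~\ref{values}. \qed

\section{Applications}\label{apps}

The density estimate also controls a shrinker near infinity. Together with the mirror symmetry, this gives the topological part of Theorem~\ref{main}.

\begin{theorem}\label{topology}
Let $M$ be a smooth, properly embedded shrinker with $\partial M=L$ and $1/2<F(M)<3/2$. Then $M$ is non-orientable and has finite topological type. If $M$ is invariant under $z\mapsto-z$, then its genus is at least two.
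\end{theorem}

\begin{proof}
As in Proposition~\ref{regularity}, $M$ is connected. It is not a half-plane, so it is non-orientable by \cite[Theorem 1]{W4}.

\smallskip
\noindent\textsl{Tangent flows.} Consider the flow $\sqrt{-t}\,M$, $t<0$, and a unit vector $\omega$. We first list the possible tangent flows at the space-time point $(\omega,0)$. By White's monotonicity and compactness theorems for flows with boundary \cite{W3}, each has the form $\sqrt{-t}\,\Sigma$. Here $\Sigma$ is an integral varifold satisfying (a), whose mod $2$ boundary is $L$ if $\omega\in L$ and is zero otherwise. So $\Sigma$ is a weak shrinker, bounded by $L$ in the first case and without boundary in the second.

The rescaling of our flow about $(\omega,0)$ by a factor $s$ is invariant under parabolic dilations about $(-s\omega,0)$. Letting $s\to\infty$, we see that $\Sigma$ is invariant under translation along $\omega$. At time $-1$ that rescaling is $M-s\omega$, whose Gaussian area is $F_{s\omega,1}(M)$. By Proposition~\ref{density}, $F(\Sigma)<3/2$ if $\omega\in L$, and $F(\Sigma)<2$ otherwise.

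By Proposition~\ref{regularity}, $\Sigma$ is the product of $\R\omega$ with a smooth, connected, properly embedded shrinking curve in $\omega^\perp$. If $\omega\in L$, the curve starts at the origin, so it is a ray by uniqueness for its differential equation. Otherwise it is empty, a line, or a round circle \cite{AL}. Hence $\Sigma$ is empty, a plane, a half-plane, or a round cylinder with axis $\R\omega$.

\smallskip
\noindent\textsl{Finite topology.} Suppose that the function $|x|$ has critical points $x_i\in M$ with $|x_i|\to\infty$. Then $x_i$ is normal to $M$, so the mean curvature at $x_i$ has size $|x_i|/2$. We may assume that $y_i=x_i/|x_i|$ converges to some $\omega$. At time $t_i=-|x_i|^{-2}$, the flow passes through $y_i$ with mean curvature of size $|x_i|^2/2$. Put
$$\lambda_i=\max\bigl(|y_i-\omega|,\,|x_i|^{-1}\bigr),$$
and rescale the flow about $(\omega,0)$ by $1/\lambda_i$. Along a subsequence, the rescaled flows converge to a tangent flow. The images of $(y_i,t_i)$ converge to a point $(y,t)$ with
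$$\max(|y|,\sqrt{-t})=1,\qquad y\cdot\omega=0.$$
The second equation holds because $(y_i-\omega)\cdot\omega=-\frac12|y_i-\omega|^2$.

In particular, $(y,t)$ is not on the line $\R\omega\times\{0\}$. By the list above, the Gaussian density of the tangent flow at $(y,t)$ is at most $1$, and it is $1/2$ if $y$ is a boundary point. By White's local regularity theorem, in its interior and boundary forms \cite{W1}, the rescaled flows have uniformly bounded curvature near $(y,t)$. But their mean curvature at the image of $(y_i,t_i)$ has size
$$\lambda_i|x_i|^2/2\ge|x_i|/2\to\infty.$$
This is a contradiction.

So the proper function $|x|$ has no critical points on $M$ outside a compact set. Along $L$ its gradient is tangent to $L$. Its normalized gradient flow therefore identifies $M\cap\{|x|\ge R\}$ with $(M\cap\partial B_R(0))\times[R,\infty)$ for large $R$. Hence $M$ has finite topological type.

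\smallskip
\noindent\textsl{The genus.} Suppose that $M$ is symmetric in the plane $P=\{z=0\}$. At a point of $M\cap P$, the tangent plane is either $P$ or orthogonal to $P$. If it is $P$, then $M$ is locally a graph over $P$ that equals its own reflection, so $M$ lies in $P$ near that point. The set of such points is thus open and closed in $M$. It is empty, because $M$ is connected and contains $L$.

Hence $M$ meets $P$ orthogonally, and $M$ is the double of $M\cap\{z\ge0\}$ along $M\cap P$. The double of an orientable surface is orientable. So $M\cap\{z>0\}$ contains a M\"obius band. This band is disjoint from its mirror image, and a surface containing two disjoint M\"obius bands has genus at least two.
\end{proof}

\begin{corollary}
For every $n\ge2$, there are infinitely many pairwise non-congruent smooth, properly embedded, non-orientable shrinkers in $\R^{n+1}$ bounded by a linear subspace of dimension $n-1$. The Gaussian densities of the corresponding boundary singularities of mean curvature flow accumulate at $3/2$.
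\end{corollary}

\begin{proof}
Take $M_k\times\R^{n-2}$. The flow generated by this shrinker is singular at the origin at time zero, and its Gaussian density there is $F(M_k)$. Two of these flows with congruent initial surfaces would be congruent. By Proposition~\ref{density}(i), $F(M_k)$ is the largest value of $F_{y,1}(M_k)$ for $y\in L$. The corresponding maximum over the boundary of the product has the same value and is a congruence invariant, so different $k$ give non-congruent shrinkers.
\end{proof}

\end{document}
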